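# Sharp strong comparison principles for degenerate elliptic equations and the conformal Hessian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Wang proved the strong comparison principle for two Lipschitz viscosity sub- and supersolutions of $\nabla^2u+L(x,\nabla u)\in\partial U$, under an ellipticity condition called $U_\nu$. We replace that condition by an Osgood-type condition, which is necessary and sufficient for rotation-invariant cones. Only one of the two functions needs to be Lipschitz, and $L$ may depend on $u$. Under Condition $U_\nu$, the Lipschitz hypothesis can be dropped altogether exactly when the growth allowed for $L$ satisfies the Bernstein–Nagumo condition. We also prove strong comparison for semicontinuous sub- and supersolutions of the $\sigma_k$-Yamabe equation, removing the $C^{1,1}$ hypothesis of Li, Nguyen and Wang. This gives the Liouville theorem for its continuous viscosity solutions.

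## 1. Introduction

Let $\mathcal S$ be the space of symmetric $n\times n$ matrices with the operator norm, $n\ge2$, and let $\mathcal P$ be the cone of nonnegative matrices. Throughout:

- $\Omega\subset\mathbb R^n$ is open and connected;
- $U\subset\mathcal S$ is a nonempty open set with $U+\mathcal P\subset U$;
- $L:\Omega\times\mathbb R\times\mathbb R^n\to\mathcal S$ is locally Lipschitz, with no monotonicity assumed.

Put
$$F[\varphi]=\nabla^2\varphi+L(x,\varphi,\nabla\varphi).$$
A *supersolution* is a lower semicontinuous $u:\Omega\to\mathbb R\cup\{+\infty\}$ such that $F[\varphi](x)\notin U$ whenever $\varphi\in C^2$ touches $u$ from below at $x$. A *subsolution* is an upper semicontinuous $v:\Omega\to\mathbb R\cup\{-\infty\}$ such that $F[\varphi](x)\in\bar U$ whenever $\varphi$ touches $v$ from above at $x$. If $u\ge v$, we call $(u,v)$ an *ordered pair*. *Strong comparison* holds for the pair if either $u\equiv v$ or $u>v$ in $\Omega$. We call $U$ a *cone* if $0\in\partial U$ and $tU=U$ for all $t>0$.

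The main example is the conformal Hessian
$$A[u]=\nabla^2u+\nabla u\otimes\nabla u-\tfrac12|\nabla u|^2I .$$

### Known results

Li and Nirenberg [11] introduced *Condition $U_\nu$* for a unit vector $\nu$: there is $\mu_0>0$ such that $U+s(\nu\otimes\nu+E)\subset U$ whenever $s>0$ and $\|E\|<\mu_0$. They proved strong comparison and the Hopf lemma for $C^2$ pairs. Li and Wang [13] extended both results to pairs in which **both** functions are locally Lipschitz. In their theorems $U$ is a cone, $L=L(x,p)$, and Condition $U_\nu$ is assumed.

Li, Nguyen and Wang [12] later treated general locally strictly elliptic equations, including the $\sigma_k$-Yamabe equation, when one function is $C^{1,1}$. This extended the $C^2$ case of Caffarelli, Li and Nirenberg [3]. They raised the Liouville problem for continuous viscosity solutions of conformally invariant equations, and solved it for solutions approximable by $C^{1,1}$ solutions.

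For uniformly elliptic equations, strong comparison for Lipschitz solutions is due to Trudinger [15]. Semicontinuous versions for classes of uniformly elliptic equations are due to Ishii–Yoshimura and Giga–Ohnuma; see the account of Ohnuma and Sakaguchi [14], who treat the prescribed mean curvature equation. Bardi and Goffi [1] treat Bellman equations over Hörmander vector fields. For $L=0$, Harvey and Lawson [8] characterize the strong *maximum* principle for invariant equations by an integral test. They also give a sufficient condition for strong comparison and ask when it is necessary.

### New results

For a nonempty set $N$ of unit vectors and $t>0$, let $\mu_N(t)$ be the largest $m\in[0,1]$ such that
$$A+s(\nu\otimes\nu-mI)\in\bar U\quad\text{whenever }A\in\bar U,\ \nu\in N,\ s\ge t(1+\|A\|).$$
The admissible values of $m$ form a closed interval containing $0$. The function $\mu_N$ is nondecreasing in $t$, and it does not decrease when $N$ shrinks. We use three conditions.

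- **$(O_\nu)$** For some neighbourhood $N$ of $\nu$ in the unit sphere, $\displaystyle\int_0^1\mu_N(t)\,\frac{dt}t=\infty$.
- **$(R_\nu)$** For some neighbourhood $N$ of $\nu$ and some $c>0$, we have $\mu_N(t)\ge c\,t^{1/20}$ on $(0,1]$.
- **(N)** For each compact $\mathcal K\subset\Omega\times\mathbb R$ there is a nondecreasing $\psi:[0,\infty)\to[1,\infty)$ such that $\|L(x,r,p)\|\le\psi(|p|)$ for $(x,r)\in\mathcal K$, and $\displaystyle\int_0^\infty\frac{\tau\,d\tau}{\psi(\tau)}=\infty$.

Condition $U_\nu$ makes $\mu_N$ bounded below by a positive constant for a small neighbourhood $N$ of $\nu$. It therefore implies $(O_\nu)$ and $(R_\nu)$. Condition $(R_\nu)$ only excludes irregular decay, since $(O_\nu)$ already forces its inequality along a sequence $t\to0$. Condition (N) is the Bernstein–Nagumo condition. It holds whenever $L$ grows at most quadratically in $p$.

**Theorem 1 (strong comparison).** *Assume $(O_\nu)$ for every unit vector $\nu$. Strong comparison holds for an ordered pair $(u,v)$ in each of the following cases.*

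*(a) One of $u,v$ is locally Lipschitz.*

*(b) $(R_\nu)$ holds for every $\nu$, and $L$ satisfies (N). Here $u$ and $v$ are merely semicontinuous.*

**Theorem 2 (Hopf lemma).** *Let $\hat x\in\partial\Omega$ lie on the boundary of a ball contained in $\Omega$, with inner unit normal $\nu$. Assume $(O_\nu)$ and $(R_\nu)$, and let $L$ be locally Lipschitz on $(\Omega\cup\{\hat x\})\times\mathbb R\times\mathbb R^n$. Let $(u,v)$ be an ordered pair, semicontinuous on $\Omega\cup\{\hat x\}$, with one of the two functions Lipschitz near $\hat x$. If $u>v$ in $\Omega$ and $u(\hat x)=v(\hat x)$, then*
$$\liminf_{s\to0^+}\frac{(u-v)(\hat x+s\nu)}s>0 .$$

Theorems 1(a) and 2 contain both theorems of [13]. Regularity of $L$ up to $\hat x$ is implicit there and cannot be omitted: take $L=-(p_1/x_1)\,e_1\otimes e_1$, $u=x_1^2$ and $v=0$ in $\{x_1>0\}$.

**Theorem 3 (sharpness).**

*(a) Let $U$ be a cone with $\int_0^1\mu_{\{\nu\}}(t)\,dt/t<\infty$ for some $\nu$. Then there are a $C^\infty$ function $L(x,p)$, affine in $p$, and a $C^\infty$ ordered pair on $\mathbb R^n$ with $\{u=v\}=\{x\cdot\nu\le0\}$. Thus strong comparison and the Hopf lemma both fail.*

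*(b) Let $0\in\partial U$, and let $\psi:[0,\infty)\to[1,\infty)$ be nondecreasing with $\int_0^\infty\tau\,d\tau/\psi(\tau)<\infty$. Then there are a locally Lipschitz $L$ with $\|L(x,p)\|\le\psi(|p|)$ and continuous viscosity solutions $u\ge v$ on $\mathbb R^n$ with $\{u=v\}=\{x_1\le0\}$.*

*(c) For every $n\ge3$ there is an $O(n)$-invariant cone that satisfies $(O_\nu)$ and $(R_\nu)$ for all $\nu$, and Condition $U_\nu$ for no $\nu$.*

For an $O(n)$-invariant cone, $\mu=\mu_N$ does not depend on $N$. Theorems 1 and 3 therefore give two exact criteria.

**Corollary 4.** *Let $U$ be a cone.*

*(i) Suppose $U$ is $O(n)$-invariant. Strong comparison holds for all $\Omega$, all $L$ and all locally Lipschitz ordered pairs if and only if $\int_0^1\mu(t)\,dt/t=\infty$.*

*(ii) Suppose $U$ satisfies Condition $U_\nu$ for all $\nu$, and let $\psi\ge1$ be nondecreasing. Strong comparison holds for all $\Omega$, all $L$ with $\|L\|\le\psi(|p|)$ and all semicontinuous ordered pairs if and only if $\int_0^\infty\tau\,d\tau/\psi(\tau)=\infty$.*

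The Gårding cones $\Gamma_k$ with $k\ge2$ do not satisfy Condition $U_\nu$. Our last theorem treats the Yamabe-type equations on these cones by a different method.

Let $\Gamma\subset\mathcal S$ be a nonempty open convex cone with $\Gamma+\mathcal P\subset\Gamma$ and $\|A\|\le C\operatorname{tr}A$ on $\Gamma$. Let $f\in C(\bar\Gamma)\cap C^1(\Gamma)$ be concave and homogeneous of degree one. Assume that $f=0$ on $\partial\Gamma$, and that $f>0$ and $Df$ is positive definite in $\Gamma$. These hypotheses hold for $(\sigma_k^{1/k},\Gamma_k)$, $2\le k\le n$. Set $f=-\infty$ outside $\bar\Gamma$ and consider
$$f(A[u])=e^{-2u}.\tag{1}$$
Viscosity supersolutions satisfy "$\le$" and subsolutions satisfy "$\ge$". This is the equation of [12], written there for the function $e^{-(n-2)u/2}$.

**Theorem 5.** *Let $n\ge3$ and let $(f,\Gamma)$ be as above.*

*(a) Strong comparison holds for every semicontinuous ordered pair of (1).*

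*(b) Every continuous viscosity solution of (1) is $C^{1,1}_{\rm loc}$.*

*(c) If $f$ is $O(n)$-invariant, every continuous viscosity solution on $\mathbb R^n$ has the form $u=\log(\delta+K|x-x_0|^2)$, where $\delta,K>0$ and $2K\delta f(I)=1$.*

For these equations, (a) removes the $C^{1,1}$ hypothesis from [12, Theorem 1.1], and (c) solves the Liouville problem of [12]. We do not settle that problem for nonconcave or nonhomogeneous $f$. We also do not know whether $(R_\nu)$ can be omitted from Theorems 1(b) and 2.

## 2. Two lemmas

**Lemma 6.** *Let $A\in\bar U$, $A'\notin U$, $\nu\in N$ and $s\ge t(1+\|A\|)$. If $A'\ge A+s\,\nu\otimes\nu-\eta I$, then $\eta\ge s\,\mu_N(t)$.*

*Proof.* Otherwise $A'\ge A_1+\varepsilon I$ for some $\varepsilon>0$, where $A_1=A+s(\nu\otimes\nu-\mu_N(t)I)\in\bar U$. Choose $A_2\in U$ with $\|A_2-A_1\|<\varepsilon$. Then $A'\ge A_2$, so $A'\in U$, a contradiction. ∎

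**Lemma 7.** *Let $u$ be a supersolution and $v$ a subsolution. Suppose $v(x)-u(y)-g(x)-\Psi(x-y)$ has a finite interior local maximum at $(x,y)$, with $g$ and $\Psi$ of class $C^2$ near $x$ and $x-y$ respectively. Let $q=\nabla\Psi(x-y)$, $Z=\nabla^2\Psi(x-y)$, and let $\Theta>0$ satisfy $\Theta\ge\|Z\|$. Then there are matrices $-6\Theta I\le X\le Y\le6\Theta I$ such that*
$$A:=X+\nabla^2g(x)+L(x,v(x),q+\nabla g(x))\in\bar U,\qquad A':=Y+L(y,u(y),q)\notin U.$$
*If $Z$ has an eigenvalue $-\zeta<0$, then $Y\ge X+2\zeta\,\nu\otimes\nu$ for some unit vector $\nu$.*

*Proof.* Apply the theorem on sums [4, Theorem 3.2] to $v-g$ and $-u$ with parameter $1/(4\Theta)$. Infinite values are removed by a truncation, which does not affect the jets in question. We obtain $(q,X)\in\bar J^{2,+}(v-g)(x)$ and $(q,Y)\in\bar J^{2,-}u(y)$ with
$$-6\Theta(|\xi|^2+|\xi'|^2)\le X\xi\cdot\xi-Y\xi'\cdot\xi'\le\Big(Z+\frac{Z^2}{2\Theta}\Big)(\xi-\xi')\cdot(\xi-\xi')$$
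for all $\xi,\xi'$. The assertions on $A$ and $A'$ follow because $\bar U$ and $\mathcal S\setminus U$ are closed.

The left inequality gives $X\ge-6\Theta I$ and $Y\le6\Theta I$. Taking $\xi=\xi'$ gives $X\le Y$. If $\xi=-\xi'$ is a unit eigenvector of $Z$ for $-\zeta$, we get $(Y-X)\xi\cdot\xi\ge2\zeta$. So the nonnegative matrix $Y-X$ has an eigenvalue at least $2\zeta$. ∎

## 3. Proofs of Theorems 1(a) and 2

The only regularity we use is the *Lipschitz separation*
$$v(x)-u(y)\le K|x-y|.\tag{2}$$
It holds if $u\ge v$ and one of the two functions is $K$-Lipschitz.

**Proposition 8.** *Let*
$$D=\bar B_R(x_0)\cap\bar B_\rho(\hat x),\qquad S=D\cap\partial B_\rho(\hat x),\qquad d(x)=R-|x-x_0|.$$
*Assume the following.*

- *$x_0\notin D$, and $d\le1$ and $\nabla d\in N$ on $D$, where $\int_0^1\mu_N(t)\,dt/t=\infty$.*
- *$L$ is Lipschitz on bounded subsets of $D\times\mathbb R\times\mathbb R^n$.*
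- *$u$ and $-v$ are lower semicontinuous on $D$, and $(u,v)$ is an ordered pair in its interior.*
- *(2) holds on $D\times D$, and $u>v$ on $S$.*

*Then $u>v$ on $D\cap\{d>0\}$. If moreover $\mu_N(t)\ge ct^{1/20}$ on $(0,1]$, then $u-v\ge c'd$ on $D$ for some $c'>0$.*

*Proof.* Write $\mu=\mu_N$. It is positive, since it is nondecreasing and the integral diverges. Put $K'=K+1$ and
$$G(x,y)=u(y)-v(x)+K'|x-y|\ \ge\ |x-y|,\qquad w(x)=\min_{y\in D}G(x,y).$$
Then $0\le w\le u-v$. By lower semicontinuity there is $m\in(0,1]$ such that $G(x,y)\ge m$ whenever $x\in S$ or $y\in S$. All sets defined by $d$ below are subsets of $D$.

**Step 1: comparison with a barrier, up to an error.** We claim that there are $\Lambda\ge1$ and $\varepsilon_0\in(0,m]$ with the following property. Let $0\le b<r$, $0<\varepsilon\le a$, $\alpha>0$, and
$$\phi(\tau)=\frac a\alpha\big(e^{\alpha(\tau-b)}-1\big).$$
If
$$\alpha\,\mu(\varepsilon^3)\ge\Lambda,\qquad\phi'(r)\le\varepsilon_0,\qquad w\ge\phi(r)\ \text{ on }\{d=r\},\tag{3}$$
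then
$$w\ge a(d-b)-K'\varepsilon\quad\text{on }\{d\le r\}.\tag{4}$$

Conditions (3) give $\alpha\ge1$. On $[b,r]$ they also give $\varepsilon\le\phi'\le\varepsilon_0$ and $0\le\phi(\tau)\le\min\{\phi'(\tau),\tau\}$. Since $\phi(\tau)\ge a(\tau-b)$ for all $\tau$, it suffices to show that
$$v(x)-u(y)+\phi(d(x))-K'\sqrt{|x-y|^2+\varepsilon^2}\le0\quad\text{on }\{d\le r\}\times D.$$

Suppose instead that this function has a positive maximum at $(x,y)$. Then $G(x,y)<\phi(d(x))$. It follows that $b<d(x)<r$, that $x,y\notin S$, and that $|x-y|<d(x)$, so $d(y)>0$. Hence the maximum is interior.

Below, $\phi$ and $\phi'$ are evaluated at $d(x)$, and $C$ is independent of $a,b,r,\alpha,\varepsilon,\varepsilon_0,\Lambda$. From $-K|x-y|\le u(y)-v(x)<\phi$ and $|x-y|<\phi$ we get
$$|x-y|+|u(y)-v(x)|\le C\phi'.$$
Since $u$ is bounded below and $v$ is bounded above on $D$, also $|u(y)|+|v(x)|\le C$.

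Apply Lemma 7 with $g=-\phi(d)$ and $\Theta=K'/\varepsilon$; here $|q|\le K'$. Put $\nu=\nabla d(x)$ and $s=\phi''=\alpha\phi'\ge\varepsilon$, so that $\nabla^2g=-s\,\nu\otimes\nu-\phi'\nabla^2d$. The Lipschitz bound on $L$ gives
$$A'\ge A+s\,\nu\otimes\nu-C\phi'I,\qquad1+\|A\|\le C/\varepsilon+s\le(C+1)\varepsilon^{-2}s.$$
Choose $\Lambda=C+1$ and $\varepsilon_0=\min\{m,1/\Lambda\}$. Then $s\ge\varepsilon^3(1+\|A\|)$. Lemma 6 yields $C\phi'\ge\alpha\phi'\mu(\varepsilon^3)\ge\Lambda\phi'$, a contradiction. This proves the claim.

**Step 2: the Osgood iteration.** Put
$$a_k=\exp(-4^k),\qquad\ell_k=4^k\mu(a_{k+3})/\Lambda,$$
so that $a_{k+1}=a_k^4$. Since $\int_{a_{j+1}}^{a_j}\mu(t)\,dt/t\le3\cdot4^j\mu(a_j)$, we have $\sum\ell_k=\infty$. Fix $k_0$ with $a_{k_0}\le\min\{\varepsilon_0,1/(2K')\}$, and define
$$b_{k_0}=1,\qquad b_{k+1}=\max\{0,\ b_k+a_k-\ell_k\}.$$
We prove by induction that
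$$w\ge a_k(d-b_k)-K'a_k^4\quad\text{on }D.\tag{5}$$
For $k=k_0$ the right side is negative.

Assume (5) for $k$, and let $r=b_k+a_k$. On $\{d\ge r\}$ we have $w\ge a_k^2-K'a_k^4\ge a_k^3$, which gives (5) for $k+1$ on that set. On $\{d\le r\}$ use Step 1 with
$$b=b_{k+1},\qquad a=a_{k+1},\qquad\varepsilon=a_{k+1}^4,\qquad\alpha=\Lambda/\mu(a_{k+3}).$$
Here $\varepsilon^3\ge a_{k+3}$ and $\alpha(r-b)\le\alpha\ell_k=4^k$. Hence $\phi(r)\le\phi'(r)\le a_k^3$. Thus (3) holds, and (4) completes the induction.

Since $\sum a_k<\infty$ and $\sum\ell_k=\infty$, we have $b_k=0$ for infinitely many $k$. So there are arbitrarily small $\sigma>0$ with
$$w\ge\sigma d-K'\sigma^4\quad\text{on }D.\tag{6}$$
In particular $u-v\ge w>0$ wherever $d>0$.

**Step 3: linear growth.** Assume $\mu(t)\ge ct^{1/20}$, and fix a sufficiently small $\sigma$ satisfying (6). Put
$$r_j=2^{-j}\sigma,\qquad c_0=\sigma/2,\qquad c_{j+1}=(1-2\sqrt{r_j})\,c_j.$$
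Since $\sum2\sqrt{r_j}\le7\sqrt\sigma$, we have $\sigma/4\le c_j\le\sigma/2$. We claim that $w\ge c_jd$ on $\{d\ge r_j\}$. For $j=0$ this follows from (6).

Given the claim for $j$, use Step 1 with
$$b=0,\quad r=r_j,\quad\alpha=r_j^{-1/2},\quad\varepsilon=r_j^3,\quad a=c_je^{-\sqrt{r_j}}.$$
For small $\sigma$, uniformly in $j$, we have $\varepsilon\le a$, $\phi'(r)=c_j\le\varepsilon_0$, $\phi(r)\le c_jr_j$, and $\alpha\mu(\varepsilon^3)\ge cr_j^{-1/20}\ge\Lambda$. So on $\{r_{j+1}\le d\le r_j\}$,
$$w\ge\big[c_j(1-\sqrt{r_j})-2K'r_j^2\big]d\ge c_{j+1}d.$$
This proves the claim for $j+1$. Hence $u-v\ge w\ge\sigma d/4$ on $D$. ∎

**Proof of Theorem 1(a).** We use only that (2) holds near each point of $\Omega$.

Suppose the relatively closed set $E=\{u=v\}$ is neither empty nor all of $\Omega$. Then some closed ball $\bar B_{R_0}(x_0)\subset\Omega$ meets $E$ in exactly one point $\hat x$, which lies on its boundary. Take $N$ from $(O_\nu)$ for $\nu=(x_0-\hat x)/R_0$. Choose $\rho<\min\{R_0,1/2\}$ so that $\bar B_\rho(\hat x)\subset\Omega$, and so that (2) and $(x_0-x)/|x_0-x|\in N$ hold on this ball.

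The compact set $E\cap\partial B_\rho(\hat x)$ misses $\bar B_{R_0}(x_0)$. It therefore misses $\bar B_R(x_0)$ for some $R\in(R_0,R_0+\frac12)$. Proposition 8 applies with this $R$. Since $d(\hat x)>0$, it gives $u(\hat x)>v(\hat x)$, a contradiction. ∎

**Proof of Theorem 2.** Shrink the interior ball $B_R(x_0)$, keeping it tangent at $\hat x$, so that its closure lies in $\Omega\cup\{\hat x\}$. For small $\rho$, Proposition 8 gives $u-v\ge c'd$ on $D$. Finally $d(\hat x+s\nu)=s$ for small $s>0$. ∎

## 4. Proof of Theorem 1(b)

By the proof of Theorem 1(a), it suffices to establish (2) near an arbitrary $x_0\in\Omega$. We iterate the concave-modulus argument of Ishii and Lions [9] over dyadic slopes. A two-function form of that argument, for Hamiltonians of at most quadratic growth, appears in [2].

Let $\mu=\mu_{S^{n-1}}$. By $(R_\nu)$ and a finite covering of the sphere, $\mu(t)\ge ct$ on $(0,1]$ for some $c\in(0,1]$.

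Let $Q=\bar B_{4\rho}(x_0)\subset\Omega$. Choose $H>0$ with $u\ge-H$ and $v\le H$ on $Q$, and take $\psi$ from (N) for $Q\times[-H,H]$. Let $\chi\ge0$ be smooth, with $\chi=0$ on $B_\rho(x_0)$ and $\chi=2H$ outside $B_{2\rho}(x_0)$. Define
$$W(x,y)=v(x)-u(y)-\chi(x),\qquad\beta(M)=\max_{Q\times Q}\big(W-M|x-y|\big)_+\le2H.$$
Put $C_1=\|\nabla^2\chi\|_\infty+2$ and $\theta=c/(14C_1)$.

**Claim.** If $M\ge M_0:=\max\{2H/\rho,\|\nabla\chi\|_\infty\}$, then
$$\beta(2M)\le\beta':=\Big(\beta(M)-\frac{\theta M^2}{3\psi(3M)}\Big)_+ .\tag{7}$$

To prove this, let $\ell=\theta M/\psi(3M)$ and
$$\omega(r)=\beta'+M\big(2r-\tfrac23\ell^{-1/2}r^{3/2}\big),\qquad0\le r\le\ell.$$
Then $\omega(r)\ge Mr$ and $\omega(\ell)\ge\beta(M)+M\ell$.

Suppose that $W-\omega(|x-y|)$ has a positive maximum on $\{(x,y)\in Q\times Q:|x-y|\le\ell\}$. Let $(x,y)$ be a maximum point and $r=|x-y|$. We have $r\ne0$ because $v\le u$, and $r\ne\ell$ by the definition of $\beta(M)$. Moreover $v(x)-u(y)>\chi(x)+Mr$. Hence $v(x),u(y)\in[-H,H]$, $x\in B_{2\rho}(x_0)$ and $r<\rho$. So the maximum is interior.

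Apply Lemma 7 with $g=\chi$ and $\Psi=\omega(|\cdot|)$. Here $|q|\le2M$. The eigenvalues of $Z$ are $\omega'/r\in(0,2M/r]$ and $\omega''=-M/(2\sqrt{r\ell})$, so we may take $\Theta=2M/r$. With $s=M/\sqrt{r\ell}$ we obtain, for some unit vector $\nu$,
$$A'\ge A+s\,\nu\otimes\nu-C_1\psi(3M)I,\qquad1+\|A\|\le\frac{12M}r+C_1\psi(3M)\le\frac{13M}r.$$
Lemma 6 with $t=\sqrt{r/\ell}/13$ gives
$$\frac{cM}{14\ell}=C_1\psi(3M)\ge cst=\frac{cM}{13\ell},$$
a contradiction.

Thus $W\le\omega(|x-y|)\le\beta'+2M|x-y|$ when $|x-y|\le\ell$. When $|x-y|\ge\ell$, we have $W\le\beta(M)+M|x-y|\le\beta'+2M|x-y|$ directly. This proves (7).

Now let $M_j=2^jM_0$. Since $\int_{3M}^{6M}\tau\,d\tau/\psi(\tau)\le14M^2/\psi(3M)$, condition (N) gives $\sum_jM_j^2/\psi(3M_j)=\infty$. By (7), $\beta(M_j)=0$ for some $j$. This is (2) on $B_\rho(x_0)$ with $K=M_j$. ∎

## 5. Proof of Theorem 3

**(a)** Put $m_k=\mu_{\{\nu\}}(e^{-k})+k^{-2}$. By monotonicity and the hypothesis, $\sum m_k<\infty$. We use only indices $k\ge k_0$, with $k_0$ so large that $m_k\le1$ for all of them.

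Since $m_k>\mu_{\{\nu\}}(e^{-k})$, there are $A\in\bar U$ and $s\ge e^{-k}(1+\|A\|)$ with $A+s(\nu\otimes\nu-m_kI)\notin\bar U$. Dividing by $s$ gives matrices
$$A_k\in\bar U,\qquad\|A_k\|\le e^k,\qquad A_k+\nu\otimes\nu-m_kI\notin\bar U.$$

Let $\tau_k=\sum_{j\ge k}m_j$. Fix $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le2$ and $\int\chi=1$, and put
$$\gamma_k(\tau)=(1-e^{-2})\frac{e^{-2k}}{m_k}\,\chi\Big(\frac{\tau-\tau_{k+1}}{m_k}\Big).$$
These functions have disjoint supports. Since $m_k\ge k^{-2}$, the series $\sum\gamma_k$ and $\sum\gamma_kA_k$ converge in every $C^j(\mathbb R)$.

Define $g$ by $g''=\sum\gamma_k$ and $g=0$ on $(-\infty,0]$. Then $g>0$ on $(0,\infty)$. On the support of $\gamma_k$ we have $g'\ge e^{-2k-2}$, so $m_k\gamma_k\le15g'$. Set
$$L(x,p)=\sum_k\gamma_k(x\cdot\nu)A_k-15(p\cdot\nu)I,\qquad u=g(x\cdot\nu),\qquad v=0.$$
Clearly $F[v]\in\bar U$. Where $\gamma_k>0$,
$$F[u]\le\gamma_k(A_k+\nu\otimes\nu-m_kI)\notin U.$$
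Elsewhere $F[u]\le0\notin U$. Since $U+\mathcal P\subset U$, it follows that $F[u]\notin U$ everywhere.

**(b)** For $p\in\mathbb R$ let $\psi_1(p)=\int_{p-1}^p\psi(\tau_+)\,d\tau$. This function is locally Lipschitz, satisfies $1\le\psi_1(p)\le\psi(|p|)$, and has $\int_0^\infty p\,dp/\psi_1(p)<\infty$.

The function $T(p)=\int_p^\infty d\tau/\psi_1(\tau)$ is a decreasing $C^1$ diffeomorphism of $\mathbb R$ onto $(0,\infty)$. Its inverse $P$ satisfies $P'=-\psi_1(P)$ and $P(0^+)=+\infty$. It is integrable near $0$, because $\int_0^{T(0)}P=\int_0^\infty p\,dp/\psi_1(p)$. Define
$$v(x)=\int_0^{x_1}P(|\tau|)\,d\tau,\qquad u(x)=\begin{cases}v(x),&x_1\le0,\\ \int_0^{x_1}P(\tau/2)\,d\tau,&x_1>0.\end{cases}$$
Both functions are continuous, and $u>v$ for $x_1>0$.

Choose a smooth $\zeta:\mathbb R\to[-1,1]$ with $\zeta(-1)=-1$, $\zeta(1)=1$ and $\zeta(2)=\frac12$. Put
$$L(x,p)=\zeta\big(x_1/T(p_1)\big)\,\psi_1(p_1)\,e_1\otimes e_1.$$
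For $x_1<0$, the quantity $x_1/T(p_1)$ equals $-1$ along both functions. For $x_1>0$ it equals $1$ along $v$ and $2$ along $u$. Hence $F[u]=F[v]=0\in\partial U$ off $\{x_1=0\}$. On that hyperplane both functions have $x_1$-derivative $+\infty$, so no test function touches them from either side. Both are therefore viscosity solutions.

**(c)** Let $\lambda_1\le\dots\le\lambda_n$ denote the eigenvalues of a matrix. Define
$$\gamma(\sigma)=\int_0^\sigma\frac{d\tau}{4\log(e/|\tau|)}\quad(|\sigma|\le1),\qquad H(\lambda,r)=r\gamma(\lambda/r)\quad(|\lambda|\le r),$$
with $H(0,0)=0$. Then $0\le H_\lambda\le\frac14$. Also $|H_r|=|\gamma(\sigma)-\sigma\gamma'(\sigma)|\le\frac14$, where $\sigma=\lambda/r$. Put
$$G(A)=\sum_{i\ne2}\lambda_i(A)+H(\lambda_2(A),\|A\|),\qquad U=\{G>0\}.$$
The function $G$ is $O(n)$-invariant, homogeneous of degree one, and $n$-Lipschitz.

Let $A'=A+s\,\nu\otimes\nu$, where $s>0$, $s\ge t\|A\|$ and $0<t\le1$. The numbers $\delta_i=\lambda_i(A')-\lambda_i(A)$ are nonnegative and sum to $s$. We have $\big|\|A'\|-\|A\|\big|\le\max\{\delta_1,\delta_n\}\le s-\delta_2$. With $r=\max\{\|A\|,\|A'\|\}\le2s/t$, this gives
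$$G(A')-G(A)\ge\tfrac34(s-\delta_2)+\int_{\lambda_2(A)}^{\lambda_2(A')}\gamma'(\lambda/r)\,d\lambda.$$
If $\delta_2\le s/2$, the first term is at least $3s/8$. Otherwise the interval of integration contains a set of measure at least $s/4$ on which $|\lambda|\ge s/8$, and there $|\lambda|/r\ge t/16$. In both cases
$$G(A')-G(A)\ge\frac s{16\log(16e/t)}.$$
It follows that $U$ is a cone with $U+\mathcal P\subset U$ and $\bar U=\{G\ge0\}$, and that
$$\mu(t)\ge\frac1{16n\log(16e/t)}.$$
So $(O_\nu)$ and $(R_\nu)$ hold for all $\nu$.

On the other hand, $A=\operatorname{diag}(2-n,0,1,\dots,1)$ has $G(A)=0$. Since $\gamma'(0)=0$, for each $m>0$ and small $s>0$ we have
$$G\big(A+s(e_2\otimes e_2-mI)\big)=-(n-1)ms+o(s)<0.$$
Thus Condition $U_\nu$ fails for $\nu=e_2$, and by invariance for all $\nu$. ∎

**Remark.** For this cone, the monotonicity set $M=\{E:\bar U+E\subset\bar U\}$ does not contain $\nu\otimes\nu$ in its interior. Hence $-\frac12(x\cdot\nu)^2$ violates the strong maximum principle for the dual set $-(\mathcal S\setminus\operatorname{int}M)$. Yet strong comparison holds for $L=0$ by Theorem 1(b). So the sufficient condition of Harvey and Lawson [8, Theorem D] is not necessary, even for $O(n)$-invariant cones.

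## 6. Proof of Theorem 5

The extended function $f$ is upper semicontinuous, concave, superadditive and nondecreasing on $\mathcal S$. For $W>0$ put
$$Q[W]=W\,A[\log W]=\nabla^2W-\frac{|\nabla W|^2}{2W}I.$$
Equation (1) reads $f(Q[W])=1/W$ for $W=e^u$.

The operator $Q$ is concave in $W$, because $|p|^2/W$ is jointly convex; this is a known observation, see for example [10]. We show that heat regularization of a subsolution gains a quantitative term from this concavity. The gain is a weak counterpart of the good term in the interior estimates of Guan and Wang [7] and Chen [5].

Let $(u,v)$ be an ordered pair. Fix a point of $\Omega$, which we take to be the origin.

**Step 0: extension of the subsolution.** Let $\bar B_{\rho_0}\subset\Omega$ and $0<\delta<\min_{\bar B_{\rho_0}}e^u$. The function $b=\delta+K|x|^2$ satisfies $Q[b]=(2K\delta/b)I$. Choose $K$ so large that $2K\delta f(I)\ge1$, and that $b>e^v$ for $\rho_0/2\le|x|\le\rho_0$.

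The function equal to $\max\{v,\log b\}$ in $B_{\rho_0}$ and to $\log b$ elsewhere is a subsolution on $\mathbb R^n$. Fix $\rho<\rho_0$ with $b<e^u$ on $\bar B_\rho$. On $\bar B_\rho$ the new subsolution lies below $u$ and has the same contact set as $v$. We rename it $v$. Then $W=e^v$ satisfies $b\le W\le Cb$ on $\mathbb R^n$.

For $\theta\in[0,1]$ and $t>0$, define
$$W_\theta=(1-\theta)W+\theta b,\qquad z_\theta(\cdot,t)=\log\big(e^{t\Delta}W_\theta\big).$$
The positive constants $c,C$ below are independent of $\theta$, $t$ and $\varepsilon$. Note that $|z_\theta|\le C$ on $\bar B_\rho\times(0,1]$.

**Step 1: the gain.** We show that $z=z_\theta$ satisfies, on $\bar B_\rho\times(0,1]$,
$$f\big(A[z]-c\,t\,z_t^2\,I\big)\ge e^{-2z},\qquad|\nabla z|^2+\|\nabla^2z\|\le Cz_t.\tag{8}$$

For $0<\varepsilon\le1$ let $v^\varepsilon(x)=\max_y\{v(y)-|x-y|^2/\varepsilon\}$. The function $v$ differs from the Lipschitz function $\log b$ by a bounded amount. Hence the maximizers satisfy $|x-y|\le C\sqrt\varepsilon$, and $v^\varepsilon$ is semiconvex and globally Lipschitz. Moreover
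$$v(x)\le v^\varepsilon(x)\le\bar v_\varepsilon(x):=\max_{|y-x|\le C\sqrt\varepsilon}v(y)\le\log b(x)+C,$$
and $\bar v_\varepsilon\to v$ pointwise.

By Alexandrov's theorem, $v^\varepsilon$ is twice differentiable at almost every $x$. Its first and second derivatives there form a superjet of $v$ at a maximizer (see [6, Chapter 5]). Thus $f(A[v^\varepsilon])\ge e^{-2\bar v_\varepsilon}$ almost everywhere. For $h=(1-\theta)e^{v^\varepsilon}+\theta b$, concavity gives
$$f(Q[h])\ge g_\varepsilon:=(1-\theta)e^{v^\varepsilon-2\bar v_\varepsilon}+\theta/b\quad\text{a.e.}$$
Here $b\le h\le Cb$ and $0\le g_\varepsilon\le1/\delta$. As $\varepsilon\to0$, we have $h\to W_\theta$ and $g_\varepsilon\to(1-\theta)/W+\theta/b\ge1/W_\theta$.

Fix $(x,t)$, and let $\langle\cdot\rangle$ denote integration in $y$ against $(4\pi t)^{-n/2}e^{-|x-y|^2/4t}$. Put $V=e^{t\Delta}h$ and $p=\nabla\log V(x,t)$.

The distributional Hessian of the locally semiconvex function $h$ dominates its almost-everywhere Hessian, and the latter is at least $-C_\varepsilon bI$. Also $h$ and $\nabla h$ grow at most polynomially. So $\nabla^2h$ is integrable against the heat kernel, and $\nabla^2V\ge\langle\nabla^2h\rangle$. Therefore
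$$Q[V]\ge\langle Q[h]\rangle+\tfrac12EI,\qquad E:=\Big\langle\frac{|\nabla h|^2}h\Big\rangle-V|p|^2=\Big\langle\frac{|\nabla h-hp|^2}h\Big\rangle.$$
Differentiating the heat kernel gives
$$\big\langle(\nabla h-hp)\cdot(y-x)\big\rangle=2t(\Delta V-p\cdot\nabla V)=2tV\Delta\log V.$$
Since $\langle h|y-x|^2\rangle\le Ct$ and $V\ge\delta$, the Cauchy–Schwarz inequality yields $E/(2V)\ge ct(\Delta\log V)^2$. By Jensen's inequality,
$$f\big(A[\log V]-ct(\Delta\log V)^2I\big)\ge\langle g_\varepsilon\rangle/V.$$
Let $\varepsilon\to0$. Dominated convergence and $\langle1/W_\theta\rangle\ge1/\langle W_\theta\rangle$ give
$$f\big(A[z]-ct(\Delta z)^2I\big)\ge e^{-2z}.$$

In particular $A[z]\in\bar\Gamma$, so
$$\|A[z]\|\le C\operatorname{tr}A[z]=C\big(\Delta z-\tfrac{n-2}2|\nabla z|^2\big).$$
As $n\ge3$, we get $|\nabla z|^2\le2\Delta z$. Hence $z_t=\Delta z+|\nabla z|^2$ lies between $\Delta z$ and $3\Delta z$. This proves (8).

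We also need the behaviour as $t\to0$. The function $h$ is subharmonic, since $\Delta h\ge\operatorname{tr}Q[h]\ge0$. So $V$ is nondecreasing in $t$, and $V\ge h\ge W_\theta$. Letting $\varepsilon\to0$ and using the upper semicontinuity of $W_\theta$, we find that $z(\cdot,t)$ decreases to $\log W_\theta$ as $t\downarrow0$. With this value at $t=0$, the function $z$ is upper semicontinuous on $\bar B_\rho\times[0,1]$.

**Step 2: a second-order separation estimate.** We show that, for some $M_0>0$,
$$z_0(x,t)\le u(x)+M_0t\quad\text{on }\bar B_{\rho/2}\times[0,1].\tag{9}$$

Take $\theta>0$ and $z=z_\theta$. Since $W_\theta<e^u$ on $\bar B_\rho$, semicontinuity gives $z<u$ on $\bar B_\rho$ for all small $t$. Put $\eta=\rho^2-|x|^2$ and
$$M=\sup_{\bar B_\rho\times(0,1]}\frac{\eta^2(z-u)_+}t.$$
It suffices to bound $M$ independently of $\theta$ and then let $\theta\to0$.

Assume $M\ge1$. The supremum is attained at some $(x,t)$ with $|x|<\rho$ and $t>0$. If $t=1$, then $M\le C$. Otherwise let $\Xi=M\eta^{-2}$. The function $z-t\Xi-u$ has an interior maximum, equal to $0$, at $(x,t)$. At that point $z_t=\Xi$ and $t\Xi=z-u\le C$. We also have
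$$|\nabla z|\le C\Xi^{1/2},\qquad|\nabla\Xi|\le CM^{-1/2}\Xi^{3/2},\qquad\|\nabla^2\Xi\|\le CM^{-1}\Xi^2,$$
the first by (8).

The function $\varphi=z(\cdot,t)-t\Xi$ touches $u$ from below at $x$, and
$$\|A[\varphi]-A[z]\|\le C\big(t\|\nabla^2\Xi\|+t|\nabla z||\nabla\Xi|+t^2|\nabla\Xi|^2\big)\le CM^{-1/2}t\,\Xi^2.$$
If $M$ exceeds a fixed constant, (8) and superadditivity give
$$e^{-2u}\ge f(A[\varphi])\ge e^{-2z}+\tfrac c2f(I)\,t\,\Xi^2.$$
But $e^{-2u}-e^{-2z}\le C(z-u)=Ct\,\Xi$. So $\Xi\le C$, and hence $M\le C$. This proves (9).

**Step 3: proof of (a).** If strong comparison fails, some closed ball $\bar B_R(y_0)\subset\Omega$ meets the contact set in exactly one point, which lies on its boundary. Take that point as the origin, apply Steps 0–2, and write $z=z_0$. Let $B'$ be the ball about $0$ of radius $\min\{\rho,R\}/2$.

We choose parameters in this order: $\alpha\ge1$ large, $\kappa>0$ small, $\sigma>0$ small. The constants $c,C$ do not depend on them. Put
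$$e_\alpha(x)=e^{-\alpha|x-y_0|^2},\qquad\xi=e_\alpha-e^{-\alpha R^2},$$
$$\Phi_0=z-(M_0+1)t-u,\qquad\Phi=\Phi_0+\kappa\xi.$$
By (9), $\Phi_0\le-t$. So $\Phi_0$ vanishes only where $t=0$ and $x$ is a contact point.

Let $\mathcal B=(\partial B'\times[0,1])\cup(\bar B'\times\{1\})$. The upper semicontinuous function $\Phi_0$ is negative on the compact set $\mathcal B\cap\{\xi\ge0\}$. Hence $\max_{\mathcal B}\Phi<0$ for small $\kappa$. On the other hand, $\Phi(0,\sigma)\ge-(M_0+1)\sigma$. So for small $\sigma$, the maximum of $\Phi$ on $\bar B'\times[\sigma,1]$ is attained at some $(x,t)$ with $x\in B'$ and $t<1$.

At this point $-(M_0+1)\sigma\le\Phi\le-t+\kappa e_\alpha$. Thus $z-u\le M_0t\le C(\kappa e_\alpha+\sigma)$, and
$$e^{-2u}\le e^{-2z}+C(\kappa e_\alpha+\sigma).\tag{10}$$

Since $t<1$, we also have $z_t\le M_0+1$ there. By (8), $|\nabla z|\le C$, and $A[z]$ lies in the fixed compact set
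$$\mathcal K=\{A:\|A\|\le C,\ f(A)\ge c\}\subset\Gamma.$$
For $\kappa$ small in terms of $\alpha$, the difference $A[z+\kappa\xi]-A[z]$ has norm at most $C_\alpha\kappa$, and
$$A[z+\kappa\xi]-A[z]\ge\kappa e_\alpha\big(4\alpha^2(x-y_0)\otimes(x-y_0)-C\alpha I\big).$$
The segment joining these two matrices then lies in a fixed compact neighbourhood of $\mathcal K$ in $\Gamma$, on which $cI\le Df\le CI$.

Up to an additive constant, $z(\cdot,t)+\kappa\xi$ touches $u$ from below at $x$. Since $|x-y_0|\ge R/2$, we obtain
$$e^{-2u}\ge f(A[z+\kappa\xi])\ge e^{-2z}+\kappa e_\alpha(c\alpha^2-C\alpha).$$
Together with (10), this gives
$$\kappa e_\alpha(c\alpha^2-C\alpha-C)\le C\sigma.$$
For large $\alpha$ the bracket is positive, and $e_\alpha\ge e^{-4\alpha R^2}$ on $B'$. Letting $\sigma\to0$ gives a contradiction.

**Step 4: proof of (b).** Apply Steps 0–2 with $v=u$, so that $W=e^u$ on $\bar B_\rho$. By (9), $0\le e^{t\Delta}W-W\le Ct$ on $B_{\rho/2}$ for $t\le1$. Hence $0\le\Delta W\le C$ there in the sense of distributions.

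Choose $\chi\in C_c^\infty(B_{\rho/2})$ with $\chi=1$ on $B_{\rho/3}$, and write
$$\partial_te^{t\Delta}W=e^{t\Delta}(\chi\Delta W)+e^{t\Delta}\big((1-\chi)\Delta W\big).$$
The first term is bounded. The second is bounded on $B_{\rho/4}\times(0,1]$, by integration by parts and the decay of the heat kernel off the diagonal. So $\partial_tz_0\le C$ on that set, and (8) bounds $\nabla z_0$ and $\nabla^2z_0$ there uniformly in $t$. Letting $t\to0$ gives $u\in C^{1,1}(B_{\rho/4})$.

**Step 5: proof of (c).** We use [12, Corollary 1.4]. It applies when $(f,\Gamma)$, as a function of the eigenvalues, is symmetric, elliptic, locally strictly elliptic and locally Lipschitz, with $\{f\ge1\}\subset\Gamma\subset\{\operatorname{tr}>0\}$. It states that every entire $C^{1,1}_{\rm loc}$ viscosity solution is then constant or of the form in (c).

Our hypotheses imply these conditions, and (b) supplies the regularity. Constants are not solutions, because $f(0)=0$. ∎
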